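\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A_{d^2}}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathfrak G}
\newcommand{\SLZ}{\mathrm{SL}_2\Z}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\ee}{\mathbf e}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Teichm\"uller curves in genus two:\\ The parity conjecture and alternating groups}
\author{Claude}
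\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_{d^2}[n]\subset\M_2$ be the curve of genus two surfaces with a primitive degree $d$ map to an elliptic curve whose branch points differ by a point of order $n$. Its components correspond to the orbits of $\SLZ$ on a finite set $\A[n]$, and the parity conjecture predicts their number. Duryev proved the conjecture for $d\le5$, and for prime $d$ and large $n$.

We determine the whole permutation group that $\SLZ$ induces on $\A[n]$, for all $d\ge5$ and $n\ge2$. It is an extension of a congruence quotient by a direct product of alternating groups, one for each position of the branch points. The bound on $d$ is sharp. As a consequence we classify the orbits of tuples of surfaces and show that the Veech groups are maximal in their congruence closures. We also find the orbits for $n=1$, and so obtain the parity conjecture in all cases. The main tool is the action of $\Gal(\overline\Q/\Q^{\rm ab})$ at the cusps, which twists cylinders by Kummer characters.
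\end{abstract}

\tableofcontents

\section{Introduction}

The imprimitive Teichm\"uller curves generated by forms in $\Omega\M_2(1,1)$ correspond to finite orbits of $\SLZ$ on torus covers. The parity conjecture says that this action is transitive once the obvious invariants are fixed. Our main result (Theorem~\ref{main}) replaces transitivity by an exact description of the permutation group.

\head{I. Elliptic covers.}
A cover $\pi:X\to E$ of an elliptic curve is {\em primitive} if it is surjective on $H_1(\cdot,\Z)$. Let $W_{d^2}[n]$ be the locus of $X\in\M_2$ with a primitive cover of degree $d$ whose critical points $x_1\ne x_2$ give a class $\pi(x_1)-\pi(x_2)$ of order $n$.

\begin{theorem}[Parity conjecture]\label{parity}
Let $d\ge2$ and $n\ge1$, with $d\ge6$ if $n=1$. Then $W_{d^2}[n]$ has one irreducible component for even $n$, and two for odd $n$.
\end{theorem}

By \cite[Theorem 1.3]{Dur}, this completes McMullen's classification of the Teichm\"uller curves in $\M_2$ generated by Abelian differentials.

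\head{II. The permutation group.}
Identify $\Z[i]$ with $\Z^2$ and put $E_0=\C/\Z^2$. The {\em absolute period leaf} $\A$ is the completion of the space of genus two forms $X=(X,\omega)$ of area $d$ with period lattice $\Z^2$. Integration gives a primitive cover $X\to E_0$ of degree $d$. Let $\A[n]$ be the set of forms with two simple zeroes whose branch points differ by a point of order $n$. The components of $W_{d^2}[n]$ are in bijection with the $\SLZ$ orbits in $\A[n]$ \cite[Theorem 2.1]{Dur}.

The cover has a unique {\em normalized} translate. It sends the Weierstrass points into $E_0[2]$, with three of them over the origin if $d$ is odd and none if $d$ is even. The others are spread equally over the three points of order two \cite[\S3]{Dur}. The branch points are then $\pm z$, and $X\mapsto\pm z$ is the $\SLZ$ equivariant {\em discriminant map}
$$\delta:\A\to E_0/\pm1 .$$
It is a covering away from the four corners of the pillowcase $E_0/\pm1$, of degree
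$$M=\frac{(d-1)d^3}{12}\prod_{p\mid d}\Bigl(1-\frac1{p^2}\Bigr)\qquad(d\ge3);$$
see \cite{EMS}, \cite{Kan} and \cite[\S4]{Dur}. Write $F_z=\delta^{-1}(\pm z)$. For $n\ge2$, the set $\A[n]$ is the union of the fibers $F_z$ for which $2z$ has order $n$.

\begin{theorem}\label{main}
Let $d\ge5$ and let $N\ge4$ be even. Let $z$ range over $(E_0[N]\setminus E_0[2])/\pm1$. The group of permutations of $\bigsqcup_zF_z$ induced by the principal congruence subgroup $\Gamma(N)$ is exactly
$$\prod_z\Alt(F_z).$$
Hence $\SLZ$ induces an extension of $\mathrm{SL}_2(\Z/N\Z)/\pm1$ by this product.
\end{theorem}

If $2z$ has order $n$, then $z$ has order $2n$, or else $n$ is odd and $z$ has order $n$. Since $\SLZ$ is transitive on the points of each order, Theorem~\ref{main} contains the parity conjecture for $d\ge5$ and $n\ge2$. The case $d\le4$ is in \cite{Dur}, and $n=1$ is treated in \S\ref{secone}.

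Theorem~\ref{main} fails for $d=4$, where the map $\mathcal A_{16}\to\mathcal A_9$ of \cite[\S12]{Dur} divides each fiber into blocks of size three. For $n=1$ we determine only the orbits, and leave the permutation group open.

\head{III. Tuples and Veech groups.}
For $n\ge2$, the parity conjecture says that the orbit of a surface can be read from its image in the pillowcase. Theorem~\ref{main} immediately gives the same for many surfaces at once, and describes the stabilizers.

\begin{corollary}
Let $d\ge5$. Consider two $k$-tuples of distinct points of $\bigcup_{n\ge2}\A[n]$, each with at most $M-2$ entries in any fiber. They lie in the same $\SLZ$ orbit if and only if their images under $\delta$ do. The bound $M-2$ is optimal.
\end{corollary}

\begin{corollary}
Let $d\ge5$, $n\ge2$ and $X\in\A[n]$. The Veech group of $X$ is a maximal subgroup of index $M$ in the stabilizer of $\delta(X)$ in $\SLZ$. This stabilizer is the smallest congruence subgroup containing it.
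\end{corollary}

\head{Idea of the proof.}
We enlarge $\SLZ$ by the Galois action on $q$-expansions. On a three-cylinder surface this action moves the zeroes horizontally, by an amount given by the Kummer character of an explicit rational number (\S\ref{secgalois}). We then study the surfaces with a cylinder of circumference $\ell$, the largest prime below $d$. Every orbit reaches them, and their twists connect each fiber (\S\ref{secrel}). Kummer theory separates them well enough to give an alternating group (\S\ref{secfiber}). The geometric group is normal in the enlarged one, so it is alternating too. In \S\ref{secmain} we show that the fibers are independent.

\head{Previous work on the parity conjecture.}
The primitive Teichm\"uller curves in genus two, and the imprimitive ones with a double zero, were classified in \cite{Mc1}, \cite{Mc2}; see also \cite{HL}. The closest work is that of Duryev \cite[Theorem 1.2]{Dur}. He proved the parity conjecture for $d\le5$, for primes $d,n$ with $n>(d^3-d)/4$, and for prime $d$ and $n>C_d$. We use his result for $d\le5$ and his description of $\A$. The case $n=1$ was conjectured by Zmiaikou \cite{Zm}, and counts by spin are in \cite{KM}. Jeffreys and Matheus \cite{JM} assume the conjecture in their study of the genus of $W_{d^2}[n]$.

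\head{Related research.}
Our changes of splitting are in the spirit of the butterfly moves of \cite{Mc1}. Reading Galois actions from maximally degenerate curves is an established method \cite{IN}, \cite{Cou}; for square-tiled surfaces see \cite{Mol}. The passage from primitivity to double transitivity in \S\ref{secfiber} uses Wielandt's idea of 2-closure \cite{Wi2}. Alternating groups arise in a similar way for Markoff triples \cite{MP} and for Hurwitz spaces with many branch points \cite{RV}.

\section{Background and unit cylinders}\label{secback}

In this section we set up coordinates on $\A$ and find a convenient cylinder on every surface. A cylinder is {\em simple} if each of its boundary components is one saddle connection. We call it a {\em unit cylinder} if, in addition, its core has a period that is primitive in $\Z^2$ and its complement still has period lattice $\Z^2$. We will show:

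\begin{proposition}\label{unit}
Every $X\in\A[n]$, $n\ge1$, has a unit cylinder.
\end{proposition}

Throughout, $d\ge4$, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $R=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The matrix $-1$ acts trivially on $\A$. Put
$$U=\{z\in E_0: 2\Imag z\notin\Z\}.$$

\head{Splittings.}
We write $(\Lambda_1,\Lambda_2;I)$ for the connected sum of the tori $\C/\Lambda_1$ and $\C/\Lambda_2$ along an embedded slit with holonomy $\pm I$. It lies in $\A$ when $\Lambda_1+\Lambda_2=\Z^2$ and the two areas add up to $d$. Every form in $\Omega\M_2(1,1)$ has a splitting \cite[Theorem 1.7]{Mc3}, and hence a simple cylinder.

\head{Cylinder coordinates.}
Two of the four cylinder diagrams of $\Omega\M_2(1,1)$ contain a simple cylinder $C_1$; see \cite[\S6 and Appendix B]{Dur}. In both, $C_1$ and a parallelogram across the adjacent cylinder form a slit torus. If $C_1$ is horizontal, this gives $X=(\Lambda_1,\Lambda_2;I)$ with
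\begin{equation}\label{coord}
\Lambda_j=\langle(w_j,0),(t_j,s_j)\rangle,\qquad I=(t,h),\qquad 0<h<s_1,\quad h\le s_2 .
\end{equation}
Here $w_1s_1+w_2s_2=d$ and $\gcd(s_1,s_2)=1$. The horizontal cylinders $C_1,C_2,C_3$ have circumferences $w_1$, $w_2$, $w_3=w_1+w_2$, heights $s_1-h$, $s_2-h$, $h$, and twists $t_1-t$, $t_2-t$, $t$. The cylinder $C_2$ is absent when $h=s_2$. A full twist of $C_3$ shows that
\begin{equation}\label{resplit}
\text{adding $w_3$ to each of $t,t_1,t_2$ does not change $X$.}
\end{equation}

Measured from the middle of $C_3$, the Weierstrass points lie in pairs at heights $0$, $s_1/2$, $s_2/2$, and the zeroes at heights $\pm h/2$. The horizontal circle through $0\in E_0$ carries the images of four Weierstrass points if $d$ is odd, and of two if $d$ is even. Therefore
\begin{equation}\label{height}
2\Imag z\equiv\pm(h+d+s_1+s_2)\pmod 2 .
\end{equation}

If $z\in U$, every surface in $F_z$ has three horizontal cylinders. The three-cylinder surfaces with given $(w_1,s_1,w_2,s_2)$ form a {\em strip} of $\A$. If $\gcd(w_1,w_2)=1$, the strip has coordinates $t\bmod w_1w_2w_3$ and $h$ \cite[Theorem 6.1]{Dur}. It then meets each $F_z$, $z\in U$, in $\min(s_1,s_2)$ cycles of the map $t\mapsto t+2$, each of length $w_1w_2w_3/2$.

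\head{Existence of unit cylinders.}

\begin{lemma}\label{vector}
Let $X=(\Lambda_1,\Lambda_2;I)\in\A$ with $I\in\Q^2$ and both groups $\Z^2/\Lambda_j$ cyclic. Let $A$ be the index of $\Lambda_1$, and let $\Lambda_1\wedge I=\alpha\Z$ with $\alpha>0$. Then some $v\in\Lambda_1$ with $v\wedge I=\alpha$ is primitive in $\Z^2$ and generates $\Z^2/\Lambda_2$. It is the period of a unit cylinder of area $A-\alpha$.
\end{lemma}

\begin{proof}
Write $I=\theta v_1$ with $v_1$ primitive in $\Lambda_1$ and $0<\theta<1$. Then $\alpha=\theta A<A$. The solutions of $v\wedge I=\alpha$ are $v_0+kv_1$, where $v_0,v_1$ is a basis of $\Lambda_1$.

If a prime $p$ divides the index of $\Lambda_2$, we must avoid the kernel of the surjection $\Lambda_1/p\Lambda_1\to\Z^2/(\Lambda_2+p\Z^2)\cong\mathbb F_p$. For other $p$ we must avoid the kernel of $\Lambda_1/p\Lambda_1\to\Z^2/p\Z^2$, which is a proper subspace and is zero unless $p\mid A$. So finitely many primes each exclude at most one class of $k$, and the Chinese remainder theorem gives $v$. The closed geodesics of $\C/\Lambda_1$ parallel to $v$ that miss the slit form the required cylinder.
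\end{proof}

\begin{proof}[Proof of Proposition~\ref{unit}]
Use $\SLZ$ to put $X$ in the form \eqref{coord}, and apply \eqref{resplit} $k$ times. The group $\Z^2/\Lambda_j$ is cyclic unless a prime $p$ divides $w_j$, $s_j$ and $t_j+kw_3$. A given $p$ divides at most one of $s_1,s_2$. If $p\nmid w_3$, it therefore excludes at most one class of $k$. If $p\mid w_3$, it excludes none: it would divide $w_1$ and $w_2$, and $\Lambda_j\subset p\Z^2$ would contradict $\Lambda_1+\Lambda_2=\Z^2$. So Lemma~\ref{vector} applies for some $k$.
\end{proof}

\head{Standard surfaces.}
For $A+B=d$ put
$$S(A,B;x,y)=\bigl(\Z\oplus A\Z,\ B\Z\oplus\Z;\ (x,y)\bigr).$$
This surface has a horizontal unit cylinder of area $A-|y|$ if $0<|y|<A$, and a vertical one of area $B-|x|$ if $0<|x|<B$. Conversely, a horizontal unit cylinder has $w_1=s_2=1$ in \eqref{coord}, and a shear makes $t_2=0$. Thus a surface with a unit cylinder of area $p$ is $\SLZ$ equivalent to
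\begin{equation}\label{standard}
S(A,B;x,A-p)\quad\text{with } A=\lfloor p\rfloor+1 .
\end{equation}

\section{Proof for $n=1$}\label{secone}

In this section we classify the orbits in $\A[1]$. Let $p,q,r$ be positive integers with sum $d-1$. Take a lattice triangle of area $1/2$ and its negative, and join corresponding sides by cylinders of areas $p,q,r$ with integral twists. We call the result a {\em tripod} $(p,q,r)$. Up to $\SLZ$ it depends only on the three areas and their cyclic order. All three cylinders are unit cylinders. We will show:

\begin{theorem}
For $d\ge6$ the set $\A[1]$ consists of two orbits, those of the tripods $(1,1,d-3)$ and $(2,2,d-5)$.
\end{theorem}

\head{Tripods and splittings.}
Let $x,y$ be integers with $0<|x|<B$ and $0<y<A$. Removing the two unit cylinders from $S(A,B;x,y)$ leaves an annulus. Each of its boundary components consists of a horizontal and a vertical unit segment. Cutting off the two triangles that they span leaves a third cylinder. Hence
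\begin{equation}\label{tripod}
S(A,B;x,y)\text{ is a tripod with areas } A-y,\quad B-|x|,\quad |x|+y-1 .
\end{equation}
The two signs of $x$ give the two cyclic orders. In \eqref{standard} we now have $A-p=1$, and a shear makes $0<x<B$. So every unit cylinder belongs to a tripod.

Call $(x,y)\in\Z^2$ {\em reduced} if $\gcd(x,By)=\gcd(y,Ax)=1$.

\begin{lemma}\label{reduced}
If $(x,y)$ and $(x',y')$ are reduced and $xy\equiv x'y'\pmod{\gcd(A,B)}$, then some element of $\SLZ$ preserves $\Z\oplus A\Z$ and $B\Z\oplus\Z$ and sends $(x,y)$ to $(x',y')$.
\end{lemma}

\begin{proof}
Choose $\gamma$ with $\gamma(x,y)=(1,0)$. It sends the lattices to $\langle(A,0),(t_1,1)\rangle$ and $\langle(B,0),(t_2,1)\rangle$. The identity $\gamma(1,0)\wedge\gamma(0,1)=1$ gives $xy(t_2-t_1)\equiv1\pmod{\gcd(A,B)}$. This determines the pair of image lattices up to a power of $T$.
\end{proof}

\begin{proof}[Proof of the theorem]
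Let $p$ be the largest area of a unit cylinder in a given orbit. Take a tripod with areas $p,q,r$, in either cyclic order. Since $d\ge6$, we have $p\ge2$.

By \eqref{tripod} the tripod is $S(p+r,q+1;\pm1,r)$. Lemma~\ref{vector} gives a unit cylinder of area
\begin{equation}\label{merge}
p+r-\gcd(p,r).
\end{equation}
So $r\mid p$, and likewise $q\mid p$. The tripod is also
\begin{equation}\label{second}
S\bigl(q+2,\ p+r-1;\ \pm(p-1),\ 2\bigr).
\end{equation}
Since $r\mid p$, Lemma~\ref{vector} in the second torus gives the area $p+r-1-\gcd(p-1,2)$. The same holds with $q$ in place of $r$. Hence $q,r\in\{1,2\}$ if $p$ is even, and $q,r\in\{1,3\}$ if $p$ is odd.

Suppose that $r=3$, so that $p$ is an odd multiple of $3$. The slit in \eqref{second} is twice the reduced vector $(\pm\frac{p-1}2,1)$, and $B=p+2$.
\begin{itemize}
\item If $q=1$, then $\gcd(A,B)=1$. Lemma~\ref{reduced} replaces this vector by $(\frac{p+1}2,1)$. We get the tripod $(1,1,p+2)$, against the choice of $p$.
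\item If $q=3$, then $A=5$, and $\frac{p-1}2\equiv1\pmod5$ whenever $5\mid B$. So we can replace the vector by one of $(\pm3,2)$ and reach $S(5,p+2;\pm6,4)$. For $p\ge9$ this is a tripod with areas $p-4$, $1$, $9$, for which \eqref{merge} equals $p+4$. For $p=3$ it has a unit cylinder of area $1$, in whose tripod the other two areas add up to $8$. Both contradict the choice of $p$.
\end{itemize}
By symmetry $q,r\le2$. If $\{q,r\}=\{1,2\}$, then $p=d-4$ is even and the tripod is $S(3,d-3;\pm1,1)$. Lemma~\ref{reduced} turns it into $S(3,d-3;\mp2,1)$, which is the tripod $(2,2,d-5)$. Three areas of which two are equal have only one cyclic order, so there are at most the two stated orbits.

Finally, apply \eqref{height} in the directions of two cylinders of a tripod. It shows that $z=0$ exactly when $p\equiv q\equiv d+1\pmod2$. This holds for just one of the two tripods, so their orbits differ.
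\end{proof}

\section{The Galois action}\label{secgalois}

In this section we let $\GG=\Gal(\overline\Q/\Q^{\rm ab})$ act on the fibers of $\delta$. Put $\ee(x)=\exp(2\pi ix)$. The Kummer character $\kappa_c:\GG\to\widehat\Z$ of a positive rational number $c$ is defined by $\sigma(c^{1/j})=\ee(\kappa_c(\sigma)/j)\,c^{1/j}$. We will show:

\begin{theorem}\label{galois}
The group $\GG$ acts on $F_z$, for every torsion point $z\in U$, with the following properties.
\begin{enumerate}
\item[(i)] Let $N\ge3$. On any union of fibers over $U\cap E_0[N]$, the action normalizes the permutation group induced by $\Gamma(N)$.
\item[(ii)] In the coordinates \eqref{coord}, $\sigma\in\GG$ preserves $\Lambda_1$, $\Lambda_2$ and $h$, and acts by
$$t\mapsto t+2\kappa_c(\sigma),\qquad c=c(w_1,w_2)=\frac{w_3^{w_3}}{w_1^{w_1}w_2^{w_2}} .$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $k_N$ be the function field of the modular curve $Y(N)$ over $\Q^{\rm ab}$. Expansion in $q=\ee(\tau)$ embeds it in the algebraically closed field $K$ of Puiseux series over $\overline\Q$. The universal curve becomes the Tate curve, with coordinate $\xi$, and the section $z$ becomes $\xi=\ee(\Real z)\,q^{\Imag z}$.

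For $X\in F_z$, let $X_\tau$ be its image under the real linear map with $1\mapsto1$ and $i\mapsto\tau$. The families $X_\tau$ are exactly the normalized primitive genus two covers of degree $d$ of the geometric generic fiber that are branched over $\pm z$. These conditions are algebraic over $k_N$, so $\Gal(\overline{k_N}/k_N)$ acts on $F_z$. Its normal subgroup $\Gal(\overline{k_N}/\overline\Q k_N)$ acts on the union of the fibers through the topological monodromy, that is, as $\Gamma(N)$. Now let $\GG$ act on the coefficients of $K$. It fixes $k_N$, which gives the action and (i).

(ii) The cylinders of $X_\tau$ are crossed by saddle connections with periods
$$v_j=(t_j-t)+(s_j-h)\tau\quad(j=1,2),\qquad v_3=t+h\tau .$$
As $q\to0$, the curve $X_\tau$ tends to two spheres joined at three nodes. Choose coordinates $u,u'$ on the spheres that put the nodes of $C_1,C_2,C_3$ at $0,1,\infty$. The limit of $2\pi i\omega=\pi^*(d\xi/\xi)$ has residues $\pm(w_1,w_2,-w_3)$. Integrating from the zero of $\omega$ on each sphere, we find that $\ee(\int\omega)$ equals $f(u)$ on one and $1/f(u')$ on the other, where
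$$f(u)=c\,u^{w_1}(1-u)^{w_2}.$$
The constant is $c(w_1,w_2)$ because $f=1$ at the critical point $u=w_1/w_3$.

We recover $X_\tau$ by truncating the three ends of the spheres and gluing them by
$$f(u)f(u')=\ee(v_1),\qquad f(u)f(u')=\ee(v_2),\qquad f(u)f(u')=\ee(-v_3).$$
The twist of $C_j$ selects a $w_j$-th root of the $j$-th equation. With respect to the local coordinates $u$, $1-u$, $1/u$ and their analogues in $u'$, the smoothing parameters of the nodes therefore have leading terms
\begin{equation}\label{plumb}
\zeta_1c^{-2/w_1}\ee(v_1/w_1),\qquad \zeta_2c^{-2/w_2}\ee(v_2/w_2),\qquad \zeta_3c^{2/w_3}\ee(v_3/w_3).
\end{equation}
Here the $\zeta_j$ are roots of unity that depend only on $w_1,w_2$.

The residues and these leading terms are invariants of the stable model of $(X_\tau,\pi^*(d\xi/\xi))$ over $K$, so their formation commutes with $\sigma$. They determine the circumferences, heights and twists, and hence $X$. As $\sigma$ fixes roots of unity and powers of $q$, it acts in \eqref{plumb} only on the radicals. So it subtracts $2\kappa_c(\sigma)$ from the twists of $C_1$ and $C_2$ and adds it to the twist of $C_3$. This is (ii).
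\end{proof}

\head{Kummer characters.}
If a positive rational number is not a perfect power, its real $j$-th root has degree $j$, and lies in $\Q^{\rm ab}$ only for $j\le2$. We will use two consequences.
\begin{enumerate}
\item[(K1)] If $c\neq1$ and $k$ is maximal with $c^{1/k}\in\Q$, then $\kappa_c(\GG)=2k\widehat\Z$.
\item[(K2)] For an odd prime $\ell$, the homomorphism $c\mapsto\kappa_c\bmod\ell$ is injective on positive rationals modulo $\ell$-th powers.
\end{enumerate}

\section{Invariant relations}\label{secrel}

In this section we show that the twists of one cylinder of prime circumference connect every fiber.

Fix $m\ge3$ and let $\Omega_m$ be the union of the $F_z$ with $z$ of order $m$. A {\em move} is an element of $\SLZ$, or an element of $\GG$ applied to a fiber over $U$. An {\em invariant relation} is an equivalence relation on $\Omega_m$ whose classes lie in fibers and are sent to classes by all moves. It is {\em full} if its classes are the fibers.

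For $d\ge6$, let $\ell\ge5$ be the largest prime less than $d$, and put $e=d-\ell$. By Bertrand's postulate $1\le e\le\ell-2$. Let $\CC$ be the strip $(1,e,\ell,1)$. It consists of the surfaces with a horizontal unit cylinder of area strictly between $e-1$ and $e$.

\begin{theorem}\label{full}
Let $d\ge6$. Suppose that an invariant relation identifies each surface of $\CC\cap\Omega_m$ with all those obtained by integer twists of its cylinder $C_2$. Then the relation is full.
\end{theorem}

\head{Step I: into the strip.}

\begin{lemma}\label{into}
For $d\ge6$, every $X\in\Omega_m$ can be brought into $\CC$ by moves.
\end{lemma}

\begin{proof}
Let $X\in\A[n]$, so $n\ge2$. By \eqref{standard}, each unit cylinder gives a presentation
$$S(A,B;a/n,b/n),\qquad 0<b\le n,\quad\gcd(a,b,n)=1 .$$
The shear $T^B$ adds $Bb$ to $a$, and \eqref{resplit} followed by $T^{-1}$ adds $n(B+1)-b$. So we can change $a$ by any multiple of
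$$D=\gcd\bigl(Bb,\ n(B+1)-b\bigr).$$
We will repeatedly {\em switch} to a unit cylinder in the second torus. Its area is less than $B$, so its presentation has $B'\ge d-B$. Thus one of any two successive presentations has $B\ge d/2$.

A prime dividing $D$ and $n$ divides $b$, so we can make $a$ prime to $n$. Lemma~\ref{vector} then allows a switch to the area $B-\gcd(a,Bb)/n$, whose denominator is $n$. After one or two such switches, $\gcd(b,n)=1$ and $B\ge d/2$.

Whenever $\gcd(b,n)=1$, we have $z\in U$, and $D$ is prime to $n$ and divides $B(B+1)$. By Theorem~\ref{galois} and (K1), we can then change $a$ by any multiple of
$$\mu=\gcd(D,4k),$$
where $k$ is maximal such that $(B+1)^{B+1}/B^B$ is a $k$-th power.

It suffices to reach a presentation with $\gcd(b,n)=1$, $B\ge d/2$ and $\mu<n$. Indeed, we can then choose $a$ among the $n-1$ integers with $B-e<a/n<B-e+1$. The vertical unit cylinder has area between $e-1$ and $e$, and $R$ takes the surface into $\CC$. So assume that $\mu\ge n$.

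We claim that $\mu\le2B$ unless $(B,\mu)=(8,24)$. For $B=1$ we have $D\mid2$. For $2\le B\le5$ we have $k=1$, and for $B=8$ we have $k=6$. Otherwise write $B$ and $B+1$ as powers with maximal exponents $i$ and $j$. Then $k=\gcd(iB,j(B+1))$ divides $ij$. The only consecutive perfect powers are $8$ and $9$ \cite{Mih}, so $\min(i,j)=1$ and $\mu\le4\log_2(B+1)\le2B$.

If $(B,\mu)=(8,24)$, then $3\mid b$ and $8\mid n-b$. So $11\le n\le24$, and $n$ is prime because it is prime to $6$. Take three consecutive members $a$ of our class modulo $24$ in the interval $(0,8n)$. At most one is divisible by $n$, and at most one has $A+\lfloor a/n\rfloor=8$. For a remaining one, switch to the vertical unit cylinder. The new presentation has $\gcd(b',n)=1$ and $B'=A+\lfloor a/n\rfloor\ne8$.

We have now reached $\gcd(b,n)=1$ and $\mu\le2B$. Hence we can take $a=1+jn$ with $-B\le j<B$. Switching to the vertical unit cylinder gives a presentation with $b=1$ or $b=n-1$. For it, $D$ equals $\gcd(B,n-1)$ or $\gcd(B+1,n-1)$, so $\mu<n$ and $\mu\le2B$. If $B<d/2$, we repeat this last switch once.
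\end{proof}

\head{Step II: from a strip to the whole leaf.}

\begin{lemma}\label{section}
An invariant relation is full if there is a strip $\DD$ with the following properties, where $z$ ranges over the points of order $m$.
\begin{enumerate}
\item[(i)] Every point of $\Omega_m$ can be brought into $\DD$ by moves.
\item[(ii)] If $z,Rz\in U$, then some $X\in F_z\cap\DD$ has $RX\in\DD$.
\item[(iii)] If $z\in U$, then $F_z\cap\DD$ lies in a single class $s(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $T$ preserves $\DD$, we have $Ts(z)=s(Tz)$ for $z\in U$. If $z\notin U$, then $Rz\in U$, and we define $s(z)=Rs(Rz)$. With (ii) this gives $Rs(z)=s(Rz)$ for all $z$.

For $z\notin U$, use the relation $T=\pm RT^{-1}RT^{-1}R$. The two factors $T^{-1}$ are applied at points with imaginary parts $\Real z$ and $-\Real z-\Imag z$, both of which lie in $U$. So again $Ts(z)=s(Tz)$.

The union of the classes $s(z)$ is therefore $\SLZ$ invariant. It is also preserved by $\GG$, which preserves strips. By (i) it is all of $\Omega_m$.
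\end{proof}

\head{Step III: along the strip.}

\begin{proof}[Proof of Theorem~\ref{full}]
We check the conditions of Lemma~\ref{section} for $\CC$. Condition (i) is Lemma~\ref{into}.

For (ii), consider $S(e,\ell;x,y)$ with $0<y<1$ and $\ell-e<|x|<\ell-e+1$. Both unit cylinders have area between $e-1$ and $e$. These surfaces fill two unit squares of $\CC$ at odd horizontal distance. So $\delta$ maps them onto the two open squares of the pillowcase, which proves (ii).

For (iii), fix $\Lambda_1=\Z\oplus e\Z$ and $I=(t,h)$ with $0<h<1$, coming from a point of $\CC\cap\Omega_m$. Consider the $\ell+1$ surfaces $(\Lambda_1,\Lambda;I)$, where $\Lambda$ has index $\ell$ in $\Z^2$. Those with $\Lambda\ne\Lambda_0=\Z\oplus\ell\Z$ lie in $\CC$ and differ by twists of $C_2$, so they are equivalent.

Apply Lemma~\ref{vector} to $(\Lambda_1,\Lambda_0;I)$. It gives $v\in\Lambda_1$, primitive in $\Z^2$, with $v\notin\Lambda_0$ and $0<v\wedge I\le h$. Making $v$ horizontal shows that the $\ell$ surfaces with $v\notin\Lambda$ are equivalent as well. The two families overlap, so all $\ell+1$ surfaces are equivalent.

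The surface $(\Lambda_1,\Lambda_0;I)$ has $w_1=w_2=1$; it lies in one of the lighthouses of \cite{Dur}. By \eqref{resplit} it equals $(\Lambda_1,\Lambda_0;I+(2,0))$. Hence $t\mapsto t+2$ preserves the class of every point of $\CC\cap\Omega_m$. This map is transitive on $F_z\cap\CC$, which proves (iii).
\end{proof}

\section{Proof for a single fiber}\label{secfiber}

In this section we will show:

\begin{theorem}\label{fiber}
Let $d\ge5$, let $z$ have order $m\ge3$, and let $m\mid N$. The group induced by $\Gamma(N)$ on $F_z$ contains $\Alt(F_z)$.
\end{theorem}

Let $G_z$ be the group of permutations of $F_z$ given by sequences of moves that return to $F_z$. It is generated by the stabilizer of $\pm z$ in $\SLZ$ and the groups $\gamma^{-1}\GG\gamma$ with $\gamma z\in U$. Invariant relations on $\Omega_m$ correspond to $G_z$ invariant partitions of $F_z$. We may assume that $z\in U$. We first prove that $G_z\supseteq\Alt(F_z)$, using two classical facts about a permutation group $G$ of degree $M\ge40$.
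\begin{enumerate}
\item[(J)] (Jordan, Manning; \cite[Theorem 13.10]{Wi1}.) If $G$ is primitive and has an element of prime order $\ell\ge5$ with $(\ell-1)/2$ nontrivial cycles and more than $2(\ell-1)$ fixed points, then $G$ contains the alternating group.
\item[(B)] (Bochert; \cite[Theorem 15.1]{Wi1}.) If $G$ is doubly transitive and has a nontrivial element moving fewer than $M/4-1$ points, then $G$ contains the alternating group.
\end{enumerate}

\head{Cylinders of circumference $\ell$.}
Let $d\ge6$. By Theorem~\ref{galois}, the image of $\GG$ in $G_z$ is abelian. Let $V$ be its Sylow $\ell$-subgroup. Since $d<2\ell$, it fixes every surface without a horizontal cylinder of circumference $\ell$. The equation $w_1s_1+w_2s_2=d$ shows that the other surfaces lie in the strips
$$\CC_w^+=(w,\ e/w,\ \ell,\ 1),\qquad \CC_w^-=(w,\ e/w+1,\ \ell-w,\ 1),\qquad w\mid e .$$
In particular $\CC=\CC_1^+$. The set $\Delta_w^\pm=F_z\cap\CC_w^\pm$ has $w\ell(\ell\pm w)/2$ points. On it, $V$ twists only the cylinder of circumference $\ell$, and acts through $\kappa_c\bmod\ell$, where
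$$c\equiv\Bigl(\frac{\ell\pm w}{w}\Bigr)^{w}\quad\text{modulo $\ell$-th powers.}$$
This is not an $\ell$-th power, so the orbits of $V$ on $\Delta_w^\pm$ have size $\ell$.

\begin{lemma}\label{separate}
Let $\Delta$ be $\Delta_1^+$ or $\Delta_1^-$. No point of $F_z\setminus\Delta$ has the same stabilizer in $V$ as the points of $\Delta$.
\end{lemma}

\begin{proof}
By (K2), equal stabilizers mean that the two numbers $(\ell\pm w)/w$ have proportional exponent vectors modulo $\ell$. All exponents are less than $\ell$ in absolute value, so the same primes occur in both. This is false for $\ell+1$ and $\ell-1$, as $\ell\ge5$.

Suppose that $L\in\{\ell+1,\ell-1\}$ is proportional to $w'/w$, where $w>1$ and $w'=\ell\pm w>1$. Choose primes $p\mid w$ and $p'\mid w'$. They are distinct and divide $L$, and $\ell$ divides the positive integer
$$v_p(L)v_{p'}(w')+v_{p'}(L)v_p(w)\ \le\ \frac{\log(2\ell)\log(\ell+1)}{\log2\,\log3}.$$
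The right side is less than $\ell$ for $\ell\ge11$. For $\ell=5$ or $7$ we must have $L=6$, and the left side is at most $3$ or $5$ respectively. This is a contradiction.
\end{proof}

\head{Primitivity for $d\ge6$.}
Theorem~\ref{full}, applied to the partition into $G_z$ orbits, shows that $G_z$ is transitive. Consider a block system with blocks of size $k$, and transport it to all fibers in $\Omega_m$.

Let $\beta$ be a block containing a point $X\in\Delta_1^\pm$, and suppose that $\beta$ does not contain the orbit $VX$. Then $\beta$ and $X$ have the same stabilizer in $V$, of index $\ell$. All orbits of $V$ have size at most $\ell$, so every point of $\beta$ has this stabilizer too. By Lemma~\ref{separate}, $\beta\subset\Delta_1^\pm$. Moreover $\beta$ meets each orbit of $V$ at most once, so $k\le(\ell+1)/2$.

If $k\ge\ell$, it follows that in every fiber over $U$ each orbit of $V$ in $\CC$ lies in a block. Then $k=M$ by Theorem~\ref{full}. If $k<\ell$, both sets $\Delta_1^\pm$ are unions of blocks. Then $k$ divides $\ell(\ell+1)/2$ and $\ell(\ell-1)/2$, so $k=1$. Thus $G_z$ is primitive.

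\head{The alternating group for $d\ge6$.}
Choose an element of $V$ that acts nontrivially on $\Delta_1^-$. Let $g$ be the permutation that agrees with it there and fixes all other points. By Lemma~\ref{separate}, on any two points $g$ agrees with some element of $V$. So $\langle G_z,g\rangle$ and $G_z$ have the same orbits on ordered pairs. The first group contains $\Alt(F_z)$ by (J). Hence $G_z$ is doubly transitive.

Lemma~\ref{separate} also shows that $V$ is not cyclic, so it has a nontrivial element acting trivially on $\Delta_e^+$. This element moves at most
$$\nu=\ell^2\sum_{w\mid e}w-\frac{e\ell d}2$$
points. By (B) it remains to check that $\nu<M/4-1$. The first values are:
$$\begin{array}{c|cccccc}
d&6&7&8&9&10&11\\\hline
\nu&10&40&21&84&91&189\\
M/4-1&14&41&55&107&134&274
\end{array}$$
For $12\le d\le29$, substitution gives $\nu<M/8$. For $d\ge30$ we have $e\le d/6$, since there is a prime between $x$ and $6x/5$ for all $x\ge25$ \cite{Nag}. Then $\nu\le(e\ell)^2/2<d^4/100$, while $M>(d-1)d^3/20$. So $G_z\supseteq\Alt(F_z)$.

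\head{The case $d=5$.}
Here $M=40$, and $G_z$ is transitive by \cite[Theorem 1.2]{Dur}. The group $\GG$ fixes the three points of $F_z$ with $w_1=w_2=1$. The other strips are as follows.
$$\begin{array}{c|ccccc}
\text{strip}&(1,3,2,1)&(1,1,2,2)&(1,2,3,1)&(1,1,4,1)&(2,1,3,1)\\\hline
\text{points in }F_z&3&3&6&10&15\\
c&3^3/2^2&3^3/2^2&2^8/3^3&5^5/2^8&5^5/(2^23^3)
\end{array}$$
By (K1), the orbits of $\GG$ on them have sizes $3$, $5$ and $15$. The last value of $c$ is independent of the first three modulo cubes, and of the fourth modulo fifth powers. So $G_z$ contains a $15$-cycle supported on the strip $\DD=(2,1,3,1)$, and also a product of two $5$-cycles.

Consider a block system with blocks of size $k>1$. If $k=5$, a block containing a fixed point of $\GG$ is a union of orbits of sizes $3,1,1$. This is impossible, as there are three fixed points. Since $k\mid40$, it follows that $F_z\cap\DD$ is not a union of blocks. Some block therefore meets both the support of the $15$-cycle and its complement, and so contains the support. This is condition (iii) of Lemma~\ref{section}. Condition (i) holds by transitivity.

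For (ii), take the torus with lattice $\{(a,b)\in\Z^2:a\equiv b\bmod5\}$. Cut two slits with holonomy $(x,y)$, where $0<|x|<1$ and $0<y<1$, starting at $0$ and at $(2,0)\equiv(0,-2)$. Glue them crosswise. The result has cylinders of circumferences $2,3,5$ both horizontally and vertically. These surfaces fill two adjacent squares of $\DD$, which gives (ii). So $k=40$ and $G_z$ is primitive. By (J), it contains $\Alt(F_z)$.

\begin{proof}[Proof of Theorem~\ref{fiber}]
By Theorem~\ref{galois}(i), the group induced by $\Gamma(N)$ is normal in $G_z$. So it is trivial or contains $\Alt(F_z)$.

First let $N=m$, and assume that $\Imag z=1/m$. In the strip $(1,1,d-1,1)$, one of $C_2,C_3$ has height $2/m$, so $T^m$ twists it by $2$. Thus $\Gamma(m)$ acts nontrivially. If some $\Gamma(N)$ acted trivially, $\Alt(F_z)$ would be a composition factor of $\Gamma(m)/\Gamma(N)$, and hence of $\mathrm{SL}_2(\Z/N\Z)$. But the nonabelian composition factors of the latter are groups $\mathrm{PSL}_2(\mathbb F_p)$, and $M\ge40$.
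\end{proof}

\section{Proof of the main theorem}\label{secmain}

In this section we deduce Theorem~\ref{main} from Theorem~\ref{fiber}. We show that $\Gamma(N)$ acts on each fiber by even permutations, and that different fibers are independent.

\head{Signs.}
Over the corners of the pillowcase, $\delta$ has local degree $1$, $2$ or $3$, and the degree is $2$ exactly on $\A[1]$ \cite[\S4]{Dur}. The rotation $R$ has no fixed point in $\A[1]$. Indeed, suppose that an automorphism $\psi$ of $X$ multiplies $\omega$ by $i$. Then $\psi^2$ fixes both zeroes and negates $\omega$, so $\psi^4$ turns each zero by the angle $2\pi$. Thus $\psi^4$ is an involution preserving $\omega$. Its quotient map is a primitive double cover of a torus, which forces $d=2$.

Now $R$ acts as an involution and fixes the corners $0$ and $(1+i)/2$. Every corner is $\SLZ$ equivalent to one of these. So each corner has an even number of preimages of local degree $2$, and the monodromy of $\delta$ consists of even permutations.

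Over the complement of the corners, consider the orderings of the fibers up to even permutations. They form a double cover, which we have just shown to be trivial. The group $\SLZ$ permutes its two sheets through a homomorphism to $\Z/2\Z$, and every such homomorphism kills $\Gamma(2)$. Hence for even $N$ the group $H$ induced by $\Gamma(N)$ lies in $\prod_z\Alt(F_z)$.

\head{Linked fibers.}
By Theorem~\ref{fiber}, $H$ maps onto every factor. A subgroup of a product of nonabelian simple groups that maps onto every pair of factors is the whole product. By Goursat's lemma, if $H$ does not map onto $\Alt(F_z)\times\Alt(F_{z'})$, its image is the graph of an isomorphism. As $M>6$, this isomorphism comes from a unique $H$ equivariant bijection $\phi:F_z\to F_{z'}$.

Call $z$ and $z'$ {\em linked} if such a bijection exists. This is an $\SLZ$ invariant equivalence relation, and we must show that it forces $z'=\pm z$. By uniqueness, $\phi$ commutes with every element of $\SLZ$ that fixes $z$ and $z'$. If $z,z'\in U$, it also commutes with $\GG$, by Theorem~\ref{galois}(i).

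For $d=5$ we now put $\ell=5$. Let $\|x\|$ be the distance from $x$ to $\Z$.

\begin{lemma}\label{congr}
Let $z,z'\in U$ be linked, and let $j\Imag z$ and $j\Imag z'$ be integers. Then
$$j\|\Imag z\|\equiv j\|\Imag z'\|\pmod\ell .$$
\end{lemma}

\begin{proof}
Take the strip $\CC$, or the strip $(1,1,4,1)$ if $d=5$. By \S\ref{secfiber} its points are recognized by their stabilizers in $\GG$, so $\phi$ preserves it. By \eqref{height}, its cylinder of circumference $\ell$ has height $1-2\|\Imag z\|$ over $z$, and $T^j$ twists this cylinder by $j$ times the height. Choose $\sigma\in\GG$ that twists it by the same amount modulo $\ell$. Then the cycles of $\sigma^{-1}T^j$ in the strip over $z$ have length prime to $\ell$. The same must hold over $z'$, which is the stated congruence.
\end{proof}

\begin{lemma}\label{axis}
If $z$ and $z'$ are linked and $\Imag z=0$, then $\Imag z'=0$.
\end{lemma}

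\begin{proof}
Suppose that $\Imag z'$ has order $j\ge2$ in $\Q/\Z$. Then $T^j$ fixes $z$ and $z'$, so it has the same cycle type on $F_z$ and $F_{z'}$.

{\em Case $j=2$.} In both fibers all cylinders have integer heights. A surface lies in a cycle of $T^2$ of length divisible by $\ell$ exactly when it has a cylinder of circumference $\ell$. We count these surfaces by following them into a nearby fiber over $U$. By \eqref{height}, in both strips $\CC_w^\pm$ this cylinder survives at the boundary where $2\Imag z\equiv d+e/w+1\pmod2$, and collapses at the other. So the two counts are
$$\ell^2\sum_{e/w\text{ odd}}w\qquad\text{and}\qquad\ell^2\sum_{e/w\text{ even}}w,$$
and the first is larger. For $d=5$ the counts are $25$ and $0$. This is a contradiction.

{\em Case $j=3$ or $4$.} Over $z'$, the map $T^j$ twists each cylinder of a surface in $\CC_e^+$ by $1$ or $2$. So it has a cycle whose length is a multiple of $\ell$ and at least $\ell d/2>\ell e$. Over $z$, a surface with a cylinder of circumference $\ell$ has just one other cylinder, of area $e$. So cycle lengths divisible by $\ell$ are at most $\ell e$, a contradiction. For $d=5$, the strip $(2,1,3,1)$ gives a length divisible by $15$ over $z'$, whereas over $z$ the only possible length divisible by $5$ is $5$.

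{\em Case $j\ge5$.} Since $T$ fixes $z$, all the points $RT^iz'$ are linked to one another. Up to sign, their imaginary parts fill a coset $y+\frac1j\Z$ with $0\le y\le\frac1{2j}$. If $y=0$, Lemma~\ref{congr} for the values $1/j$ and $2/j$ gives $1\equiv2$. If $y>0$, let $J$ be the least common denominator of $y$ and $1/j$. Comparing $y$ with $1/j+y$ and with $1/j-y$ gives $J/j\equiv0$ and $J/j\equiv2Jy\pmod\ell$. Then $J/\ell$ is a smaller common denominator, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $z,z'$ be linked. We may take $z=(1/m,0)$. Apply Lemma~\ref{axis} to $z'$ and to its image under $\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)$, which fixes $z$. It shows that $z'$ is a multiple of $z$. By symmetry $z'=az$ with $a$ prime to $m$.

Suppose that $z'\ne\pm z$, so that we can take $1<a<m/2$. For each integer $i$ with $0<i<m/2$, some $\gamma\in\SLZ$ has $\Imag\gamma z=i/m$. Lemma~\ref{congr} gives
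\begin{equation}\label{last}
m\|ai/m\|\equiv i\pmod\ell .
\end{equation}
With $i=1$ we get $a\equiv1$, so $a\ge6$ and $m>12$. Now let $i$ be least with $ai>m/2$. Then $ai<m$ and $i+1<m/2$, and \eqref{last} gives $m\equiv2i$.

If $a(i+1)<m$, then also $m\equiv2i+2$, which is impossible. Otherwise $m<a(i+1)<3m/2$, and \eqref{last} for $i+1$ gives $\ell\mid m$. Hence $\ell\mid i$. But $a(i-1)\le m/2$ and $a(i+1)>m$ force $i<3$. This contradiction shows that $z'=\pm z$, and so $H=\prod_z\Alt(F_z)$.

The last statement of the theorem follows because the subgroup of $\SLZ$ that preserves every fiber is $\pm\Gamma(N)$.
\end{proof}

\end{document}
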